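\documentclass[a4paper,10pt]{article}
\usepackage[margin=75pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\pr}{pr}

\title{Poissonian Gaps for Sequences of Polynomial Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
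We prove that the gap distribution of $(\alpha n^\theta \bmod 1)_{n\le N}$ tends to the exponential law, in measure with respect to $(\alpha,\theta)\in(0,\infty)^2$. We also prove that the explicit sequence $\sqrt n+n^{-\sigma}$ has Poissonian gaps for every irrational $\sigma\in(63/64,1)$, and that the Berry--Tabor spacing law holds in measure for the levels $m^\theta+\alpha n^\phi$. All three results follow from a rigidity theorem. If a point process in a strip has Poissonian first and second moments and is invariant under the shears by $1$, $x$ and one transcendental convex analytic function, then it is a Poisson process.
\end{abstract}

\section{Introduction}

Reduced modulo one, the first $N$ terms of a real sequence $(a(n))_{n\ge1}$ cut the circle into $N$ arcs. Let $P_N(s)$ be the proportion of these arcs whose length is at most $s/N$. The sequence has \emph{Poissonian gaps} if $P_N(s)\to1-e^{-s}$ for all $s>0$, as happens almost surely for independent uniform points. This is expected of $\alpha n^\theta$ for all but exceptional $\alpha$ and $\theta$. Our first theorem confirms the expectation in measure.

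\begin{theorem}\label{thm:mon}
Let $a(n)=\alpha n^\theta$. For every compact rectangle $\mathcal R\subset(0,\infty)^2$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\int_{\mathcal R}\ \sup_{s>0}\big|P_N(s)-(1-e^{-s})\big|\,d\alpha\,d\theta=0 .
\end{equation}
\end{theorem}

Thus every sequence of values of $N$ has a subsequence along which the gaps are Poissonian for almost every $(\alpha,\theta)$. The second theorem involves no averaging.

\begin{theorem}\label{thm:det}
For every irrational $\sigma\in(63/64,1)$, the sequence $\sqrt n+n^{-\sigma}$ has Poissonian gaps.
\end{theorem}

The third concerns the levels of two uncoupled power-law oscillators. Let $\mathcal A(E)$ be the area of $\{p,q\ge0: p^\theta+\alpha q^\phi\le E\}$.

\begin{theorem}\label{thm:BT}
Fix $\phi>0$. Order the numbers $\mathcal A(m^\theta+\alpha n^\phi)$, $m,n\ge1$, which lie in $[N,2N]$, and let $P_N(s)$ be the proportion of consecutive spacings that are at most $s$. Then \eqref{eq:main} holds.
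\end{theorem}

In each case we prove that the whole local point process has a Poisson limit. This is deduced from the following theorem. Let $I$ be a compact interval and let $\gamma$ be real analytic near $I$, with $\gamma''>0$. Assume that $\gamma$ is \emph{transcendental}, meaning that its graph lies in no algebraic curve. The space $V=\operatorname{span}(1,x,\gamma)$ acts on $I\times\R$ by the shears $(x,y)\mapsto(x,y+v(x))$.

\begin{theorem}\label{thm:rigid}
Let a $V$-invariant point process on $I\times\R$ have intensity $\rho\otimes dy$, with $\rho$ finite and non-atomic. If its second factorial moment measure is at most $(\rho\otimes dy)^{\otimes2}$, then it is a Poisson process.
\end{theorem}

The shears $1$ and $x$ alone do not suffice, as a random affine lattice shows. Our proof gives no rate, and so does not yield almost everywhere convergence along the full sequence in Theorems \ref{thm:mon} and \ref{thm:BT}. It does not give convergence of the higher correlation functions. It also leaves open the case of algebraic $\gamma$, which includes $\alpha n^2+\beta n$ and flat two-dimensional tori.

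\medskip
\textbf{Previous Work:} Lutsko and Technau \cite{LT2} proved that $\alpha(\log n)^A$, $A>1$, has Poissonian correlations of every order, and hence Poissonian gaps. For monomials the corresponding estimates reach only finitely many orders. The pair correlation is Poissonian for every $\alpha>0$ if $\theta<77/208$, by work of Wang \cite{W} which follows \cite{LST,RaS}. The $k$-point correlation is Poissonian if $\theta<1/(k^2+k-1)$ \cite{LT1}, and a larger range, which still shrinks with $k$, is announced in \cite{W}. Metric results on the pair correlation are in \cite{RS,AEM,RT,Sh}. Those on higher orders \cite{TY,LRT} need an exponent that grows with the order.

Rudnick, Sarnak and Zaharescu \cite{RSZ} obtained Poissonian gaps for $\alpha n^2$ along subsequences, for a null set of well approximable $\alpha$. Elkies and McMullen \cite{EM} found the gap distribution of $\sqrt n$, which is not Poissonian. Poissonian gaps are known for almost all geometric progressions \cite{ABTY} and, by work of Hauke described in \cite{Sh}, for certain Kronecker sequences along rough numbers. We know of no earlier example given by an explicit smooth function of polynomial growth. Towards the conjecture of Berry and Tabor \cite{BT}, Sinai \cite{Si} and Major \cite{Maj} proved Poisson laws for infinite-dimensional families of rough curves.

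A point $(x,y)$ defines the plane $\{v: y+v(x)=0\}$ in $V$, so Theorem \ref{thm:rigid} concerns stationary processes of planes. Davidson \cite{D} conjectured that stationary second-order line processes without parallel lines are Cox. Kallenberg \cite{K2} gave the lattice counterexample. Continuing work of Krickeberg and Papangelou, he also proved positive results under regularity assumptions on the conditional intensity \cite{K1}. We make no such assumption.

\subsection{Plan of Paper}

We assume that Theorem \ref{thm:rigid} fails and reach a contradiction in three steps.

\begin{enumerate}[label={\tt[Step \arabic*]},leftmargin=*]
\item We maximize a measure of deviation from the Poisson law. A maximizer gives a process whose self-joinings near the diagonal are graphs of symmetries, a local form of the property studied in \cite{JR}. The symmetries form a finite-dimensional group (Section \ref{s:rigid}).
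\item Using transcendence, we find an abelian group of symmetries along which two nearby configurations can diverge only by a linear change of time (Section \ref{s:alg}).
\item We follow two nearby configurations along this group and correct the time change at every scale. This adapts Ratner's shearing argument \cite{Ra} to a space that is not known to be homogeneous (Section \ref{s:shear}). The configurations never separate, which contradicts the pair correlation (Section \ref{s:end}).
\end{enumerate}
Theorems \ref{thm:mon}--\ref{thm:BT} are deduced in Section \ref{s:appl}.

\medskip
\textbf{Notation:} Put $V_x=\{v\in V:v(x)=0\}$ and $V_x^2=\{v\in V:v(x)=v'(x)=0\}$. Fix an even, continuous, compactly supported probability density $\chi$ on $V$ with $\chi(0)>0$, and let $\chi_R=R^{-3}\chi(\cdot/R)$. Locally compact spaces are second countable and carry a fixed metric. Spaces of Radon measures carry the vague topology.

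\section{Preliminaries}

We quote four results.

\begin{lemma}[\cite{MZ,HM}]\label{lem:lc}
Let $G$ be a locally compact group.
\begin{enumerate}[label=(\roman*)]
\item Some open subgroup has compact normal subgroups $C_i\downarrow\{1\}$ with Lie quotients, and one-parameter subgroups of these quotients lift.
\item Every neighborhood of $1$ contains a compact subgroup $C$ whose inclusion extends to an open homomorphism $M\times C\to G$ with discrete kernel, where $M$ is a connected Lie group.
\end{enumerate}
\end{lemma}

Second, a continuous measure-preserving action of a locally compact group on a separable measure algebra has a Borel point realization \cite{Mac}. Third, the derived algebra of a Lie algebra of real matrices is algebraic \cite[Cor.~7.9]{Bo}. The last result is needed only for Theorem \ref{thm:det}.

\begin{lemma}[{\cite[Thm.~1.1]{BV}}]\label{lem:BV}
Let $\mathcal L_{N,s}=\{((k+s)/\sqrt N,\sqrt N((k+s)^2-n)):k,n\in\Z\}$. For $f$ on the space of unimodular affine lattices with its Haar probability measure, and $N\ge2$,
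\[
\int_{-1/2}^{1/2}f(\mathcal L_{N,s})\,ds=\int f+O\big(\|f\|_{C_b^8}N^{-1/4}\log^2N\big).
\]
\end{lemma}

\textbf{Weights:} A \emph{system} is an ergodic measure-preserving Borel action $T$ of $V$ on a standard probability space $X$. Extensions are always assumed ergodic. Countably many extensions of a system have a common extension, namely an ergodic component of their relatively independent joining.

A \emph{weight} is a Borel function $\psi$ on $X\times I$ such that $\psi(T_v\omega,x)=\psi(\omega,x)$ for $v\in V_x$, such that $\psi(\cdot,x)=0$ almost surely for each fixed $x$, and such that $\Sigma|\psi|\in L^2(X)$. Here $\Sigma\psi=\sum_x\psi(\cdot,x)$. Norms and inner products of weights refer to the measure $\mathbf m$ given by $\int\psi\,d\mathbf m=\E\Sigma\psi$. Convolutions refer to the action of $V$.

\begin{lemma}\label{lem:pair}
For weights $\psi,\psi'$ on a system,
\[
\E\sum_{x\ne x'}\psi(\cdot,x)\psi'(\cdot,x')=\int\psi\,d\mathbf m\int\psi'\,d\mathbf m .
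\]
In particular $\Var\Sigma\psi=\|\psi\|_2^2$, and $\|\chi_R*\psi\|_2\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Suppose $\psi$ is supported over a closed interval $I'$. The spectral measure of $\Sigma\psi$ is then carried by the cone $\bigcup_{x\in I'}V_x^\perp$. The cones over disjoint closed intervals meet only at $0$, so by ergodicity the corresponding sums are uncorrelated. Now cut $\{x\neq x'\}$ into countably many rectangles whose sides have disjoint closures. The last assertion follows from the mean ergodic theorem.
\end{proof}

Given countably many weights $\psi$, let $\hat X$ be the union of the sets $\{\chi_R*|\psi|>0\}$. It is $V$-invariant and $\sigma$-finite. Let $\cI$ be the $\sigma$-algebra of subsets of $\hat X$ that are $V_x$-invariant over each $x$. By monotone convergence, Lemma \ref{lem:pair} extends to all non-negative $\cI$-measurable functions.

\section{Extracting a Rigid Process}\label{s:rigid}

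\begin{proposition}\label{prop:rigid}
Suppose that Theorem \ref{thm:rigid} fails. Then there exist:
\begin{itemize}
\item a locally compact group $Z$, locally the product of a Lie group and a totally disconnected group, with a continuous homomorphism $v\mapsto T_v$ from $V$ into its center;
\item a locally compact space $\Omega$ of pairs $z=(x(z),p(z))$, where $x\in I$ and $p\ne0$ lies in the weak-$*$ unit ball of $L^\infty(Z)$, on which $Z$ acts by right translation of $p$;
\item a $Z$-invariant, $V$-ergodic point process $\Xi$ on $\Omega$ with Radon intensity $m\neq0$.
\end{itemize}
They have the following properties.
\begin{enumerate}[label=(\alph*)]
\item The group $V_{x(z)}$ fixes $z$. The points fixed by $V$ form a null set, and only $1\in Z$ fixes almost every point. The fibers of $x$ are null, $x$ is almost surely injective on $\Xi$, and the second factorial moment measure is $m\otimes m$.
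\item Almost surely, for each $z\in\Xi$, the ergodic averages of $\Xi\setminus\{z\}$ along $V_{x(z)}$ converge to a law $\nu_{\Xi,z}$ of intensity $m$. There is a continuous, affine, $Z$-equivariant map $\cD$ from laws of intensity at most $m$ to $L^\infty(Z)$ such that $p(z)=\cD\nu_{\Xi,z}$.
\item Let $\mathcal C$ be the compact space of measures on $\Omega^2$ whose marginals are at most $m$. Let $m_g\in\mathcal C$ be the image of $m$ under $z\mapsto(z,gz)$, and let $\Lambda_g$ be the law of $(\Xi,g\Xi)$. For a $V$-invariant self-joining $\Lambda$ of $\Xi$, let $\pi^\Lambda\in\mathcal C$ be the intensity of pairs $(z,z')$ with $x(z)=x(z')$. For every neighborhood $\cN$ of $1$ there is a neighborhood $\cW$ of $m_1$ with this property: if $\pi\in\cW$, then at most one ergodic $\Lambda$ satisfies $\pi^\Lambda\ge\pi$, and it equals $\Lambda_g$ for some $g\in\cN$.
\end{enumerate}
\end{proposition}

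Property (b) says that a point can be recovered from the other points. It is in the spirit of the conditional intensities used in \cite{K1}.

\subsection{An Extremal Problem}

Take a counterexample to Theorem \ref{thm:rigid}. For $0\le f\in C_c(I\times\R)$, the sum of $\chi_R*f$ over the process has variance at most $\int(\chi_R*f)^2d\rho\,dy$, which tends to $0$. So almost every ergodic component has intensity $\rho\otimes dy$. It also has finite second moments and distinct $x$-coordinates, and some such component is not Poisson. Since the Laplace functional determines the law, we obtain a system and a weight $0\le\psi_0\le1$ with $\E\prod_x(1-\psi_0)\ne e^{-\|\psi_0\|_1}$. After rescaling $\chi$ to have small support, the same is true of $\chi*\psi_0$.

A weight $\psi$ on any system is \emph{admissible} if $0\le\psi\le1$ and $\|\psi1_{I'}\|_1\le\|\psi_01_{I'}\|_1$ for all intervals $I'$. Put
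\begin{gather*}
H(\psi)=\E\prod_x(1-\chi*\psi)-e^{-\|\psi\|_1},\qquad
Q(\psi)=\|\psi\|_2^2+\sum_{k\ge1}\|\chi_{t_k}*\psi\|_2^2,\\
J(\psi)=\varsigma H(\psi)-\lambda\|\psi\|_1-\lambda Q(\psi).
\end{gather*}
We choose $t_k\to\infty$ so fast that $Q(\psi_0)<\infty$. We then choose $\varsigma=\pm1$ and $\lambda>0$ so that $J(\psi_0)>0$.

\begin{lemma}
The supremum of $J$ over all systems and all admissible weights is attained.
\end{lemma}

\begin{proof}
Attach to a weight $\psi$ the stationary random measure $\xi_\psi=\sum_x\psi(T_v\omega,x)\,dv\,\delta_x$ on $V\times I$. Let $\psi_j$ be a maximizing sequence, and pass to a subsequence along which $\xi_{\psi_j}$ converges in law to some $\xi$. The limit is invariant under $(v,x)\mapsto(v+a(x),x)$ for every continuous choice of $a(x)\in V_x$. By Lemma \ref{lem:pair},
\begin{equation}\label{eq:var}
\Var\xi_{\psi_j}(\chi_R\otimes f)=\|f\cdot(\chi_R*\psi_j)\|_2^2\qquad(f\in C(I)).
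\end{equation}
Hence the intensities converge. Since $Q(\psi_j)$ is bounded, $\sum_k\Var\xi(\chi_{t_k}\otimes f)<\infty$. So almost every ergodic component of $\xi$ has the limiting intensity.

For $a_i\in[0,1]$ we have
\begin{equation}\label{eq:bon}
0\le\prod_i(1-a_i)-\Big(1-\sum_ia_i\Big)\le\sum_{i<k}a_ia_k .
\end{equation}
Apply this to the values of $\chi_R*\psi_j$ over each interval of a fine partition of $I$. By Lemma \ref{lem:pair}, the expected sum of the right sides tends to $0$ with the mesh, uniformly in $j$. Therefore $\xi(\chi_R\otimes\cdot)$ has no atom larger than $1$. So, in each ergodic component, the part of $\xi$ carried by fibers $V\times\{x\}$ of positive mass is $\xi_\psi$ for an admissible $\psi$.

Let $\xi^d$ be the remainder. By the proof of Lemma \ref{lem:pair}, the variance of $\xi^d(\chi_R\otimes 1_{I'})$ is additive in $I'$. As $\xi^d$ has no atoms in $x$, refining the partition shows that this variance is zero. Thus $\xi^d(\chi_R\otimes1)$ is a constant $c\ge0$ in each component.

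Write $\E^*$ for the average over components. Then \eqref{eq:bon} gives $\lim H(\psi_j)=\E^*e^{-c}H(\psi)$. By \eqref{eq:var}, including its limit as $R\to0$, we have $\E^*Q(\psi)\le\liminf Q(\psi_j)$. Also $\|\psi\|_1\le\lim\|\psi_j\|_1$. It follows that $0<\sup J\le\E^*\max(J(\psi),0)$, so almost every component gives a maximizer.
\end{proof}

\subsection{Local Compactness}

Fix a maximizer $\psi$. It remains one in every extension. Put
\[
F=\prod_x(1-\chi*\psi),\qquad F^!(\omega,x)=\prod_{x'\ne x}(1-\chi*\psi)(\omega,x'),\qquad
\beta=\chi*\E_{\mathbf m}[F^!\mid\cI]-\E F .
\]
Differentiating and using Lemma \ref{lem:pair}, we find at any admissible weight that
\begin{equation}\label{eq:der}
H'(\psi)\delta=-\langle\beta+H(\psi),\delta\rangle,\qquad |H''(\psi)(\delta,\delta')|\le2\|\delta\|_1\|\delta'\|_1 .
\end{equation}
Distances between weights are measured in $L^1$.

\begin{lemma}\label{lem:loc}
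In any extension the following hold.
\begin{enumerate}[label=(\roman*)]
\item We have $\beta\in L^2(\hat X)$. The set $E=\{|\beta|\ge\lambda/2\}$ has finite measure and supports every maximizer within $\lambda/4$ of $\psi$.
\item If $\delta$ is the difference of two maximizers, then $\lambda\|\delta\|_2^2\le\|\delta\|_1^2$.
\item There are $\varepsilon_0\in(0,\lambda/8)$ and $n_0$, independent of the extension, such that for $\varepsilon\le2\varepsilon_0$ every $\varepsilon/2$-separated set of maximizers within $\varepsilon$ of $\psi$ has at most $n_0$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a weight $\delta$ we have
\[
\langle F^!-\E F,\delta\rangle=\operatorname{Cov}(F,\Sigma\delta)+\langle F^!\,\chi*\psi,\delta\rangle=O(\|\delta\|_2),
\]
so $\beta\in L^2$. Decreasing $\psi$ preserves admissibility and does not increase $Q$. As $\varsigma H(\psi)>0$, \eqref{eq:der} gives $|\beta|\ge\lambda$ wherever $\psi>0$. The same holds for any other maximizer $\psi'$ and its function $\beta'$. By Lemma \ref{lem:pair}, $|\beta-\beta'|\le2\|\psi-\psi'\|_1$.

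(ii) The midpoint of two maximizers is admissible. Comparing the values of $J$ gives
\begin{equation}\label{eq:mid}
2\lambda\|\delta\|_2^2\le|H''(\tilde\psi)(\delta,\delta)|
\end{equation}
for some $\tilde\psi$ on the segment between them. Now use \eqref{eq:der}.

(iii) Otherwise there are $\varepsilon_j\to0$ and such sets of unbounded size, and we may place them all in one extension. By \eqref{eq:der}, the form $H''(\psi)$ has a bounded kernel, so it is compact on $L^2(E,\cI)$.

Moreover $H''(\tilde\psi)\to H''(\psi)$ in norm on this space as $\tilde\psi\to\psi$. To see this, split a unit vector $\delta$ at height $t$. The large part has $L^1$ norm at most $1/t$ and contributes $O(1/t)$. The small part contributes at most $t^2\E[\eta(\Sigma\chi*1_E)^2]$, where $\eta=\min(1,\Sigma|\chi*(\tilde\psi-\psi)|)+\|\tilde\psi-\psi\|_1$. This tends to $0$ by dominated convergence.

By (i) and (ii), the members of the $j$-th set differ from $\psi$ by elements of $L^2(E,\cI)$ of norm $O(\varepsilon_j)$. By compactness, two of them have a difference $\delta$ for which the right side of \eqref{eq:mid} is $o(\varepsilon_j^2)$. Then $\|\delta\|_1=o(\varepsilon_j)$, a contradiction.
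\end{proof}

\subsection{The Symmetry Group}

A \emph{copy} is a weight $\psi'$ such that $\xi_{\psi'}$ has the same law as $\xi_\psi$. Lemma \ref{lem:loc} applies to every copy. So closed balls of radius $2\varepsilon_0$ in the space of copies are compact, and their Hausdorff dimension is at most $\log_2n_0$.

For each $k$, choose an extension containing a $1/k$-separated set of copies within $\varepsilon_0$ of $\psi$ of the largest possible size. Take a common extension of these. No further extension has a new copy within $\varepsilon_0$ of $\psi$, because it would be a limit of old ones. Repeat this for a countable dense set of copies, iterate, and take the inverse limit. Let $\cO$ be the set of copies joined to $\psi$ by a chain of copies with steps less than $\varepsilon_0$. Then $\cO$ does not grow in any extension. Let $X$ be the factor generated by $\cO$.

Let $G$ be the group of automorphisms of $X$ that commute with $V$ and preserve $\cO$. It acts on $\cO$ by isometries, and we give it the topology of pointwise convergence. The copies reachable in a given number of steps form a relatively compact set. Hence $\{g:\|\psi\circ g-\psi\|_1\le\varepsilon_0/2\}$ is compact, and $G$ is locally compact. Furthermore,
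\begin{equation}\label{eq:graph}
\parbox{0.8\textwidth}{an ergodic self-joining of $X$ in which the two lifts of $\psi$ are at distance less than $\varepsilon_0$ is the graph of an element of $G$.}
\end{equation}
Indeed the two lifts of $\cO$ then coincide, and so do the $\sigma$-algebras which they generate.

Every sufficiently small compact connected subgroup of $G$ fixes $\psi$. To prove this, let $G'$ and $C_i$ be as in Lemma \ref{lem:lc}(i), and let $G'_\psi$ be the stabilizer of $\psi$. Lifting one-parameter subgroups embeds in $\cO$ a cell of the same dimension as the manifold $G'/C_iG'_\psi$. These dimensions are therefore bounded, and are constant for $i\ge i_0$. So the identity component of $C_{i_0}$ lies in every $C_iG'_\psi$, and hence in $G'_\psi$. All sufficiently small subgroups lie in $C_{i_0}$, which proves the claim.

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
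Take $M$ and a small $C$ as in Lemma \ref{lem:lc}(ii), with $\|\psi\circ c-\psi\|_1<\varepsilon_0$ for $c\in C$. Let $G_1$ be the open subgroup $MC$. Let $X_1$ be the factor generated by $\psi\circ G_1$, and let $Z$ be the quotient of $G_1$ that acts faithfully on $X_1$. The identity component of $C$ is normal in $G_1$ and fixes $\psi$, so it acts trivially. Hence small compact subgroups of $Z$ are totally disconnected, and Lemma \ref{lem:lc}(ii) gives the local structure of $Z$.

Choose a point realization of $X_1$, and form $\hat X_1$ from a dense subset of $\psi\circ Z$. Send $(\omega,x)\in\hat X_1$ to $z=(x,p)$, where $p(g)=\beta(g\omega,x)$. Let $\Xi(\omega)$ be the set of these points. By Lemma \ref{lem:loc}(i), $p\ne0$ and the intensity $m$ is Radon. Let $\Omega$ be the support of $m$.

The function $\beta$ is measurable with respect to $z$, and we claim that $\psi$ is too. The weight $\psi^*=\E_{\mathbf m}[\psi\mid z]$ is admissible. By \eqref{eq:der}, the derivative of $J$ at $\psi$ in the direction $\psi^*-\psi$ equals $2\lambda Q(\psi-\psi^*)$. So $\psi=\psi^*$, and $\Xi$ generates $X_1$. Part (a) now follows from Lemma \ref{lem:pair}. In particular, a set of $V$-fixed points of finite positive measure would give an invariant count with positive variance.

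For (b), the ergodic theorem identifies $\nu_{\Xi,z}$ with the conditional law of $\Xi\setminus\{z\}$ given $\cI$. Its intensity is $m$ by Lemma \ref{lem:pair}. Put
\[
(\cD\nu)(g)=\iint\chi(v)\prod_{z'\in\Theta}\big(1-(\chi*\psi)(T_vgz')\big)\,dv\,d\nu(\Theta)-\E F .
\]
Then $\cD\nu_{\Xi,z}=p(z)$ by the definition of $\beta$. Continuity follows on approximating $\chi*\psi$ in $L^1(m)$ by elements of $C_c(\Omega)$.

For (c), suppose that $\pi_j\to m_1$ and $\pi_j\le\pi^{\Lambda_j}$ with $\Lambda_j$ ergodic. For $f\in\psi\circ Z$, the distance between the two lifts of $f$ to $\Lambda_j$ is
\[
2\|f\|_1-2\int\min(f(z),f(z'))\,d\pi^{\Lambda_j},
\]
which tends to $0$. Lift $\Lambda_j$ to an ergodic self-joining of $X$. By \eqref{eq:graph}, for large $j$ it is the graph of some $g_j$ in a compact subset of $G$. Any limit $g$ of the $g_j$ acts trivially on $X_1$. So, along the subsequence, $\Lambda_j$ is induced by $g^{-1}g_j\in G_1$, which tends to $1$.

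It remains to prove uniqueness. Let $\pi$ be close to $m_1$, and let $\pi\le m_g$ and $\pi\le m_{g'}$ with $g,g'$ close to $1$. Then $gz=g'z$ on $E$, outside a set of measure less than $\lambda$. Let $\psi'\in\psi\circ C$ and let $h\in M$ be near $1$. By Lemma \ref{lem:loc}(i), the difference $\psi'\circ hg-\psi'\circ hg'$ is supported on that set. By Lemma \ref{lem:loc}(ii) and Cauchy--Schwarz, it vanishes. Write $g'g^{-1}=lc$ with $l\in M$ and $c\in C$. Then $lc$ fixes $\psi'$, and so does $hlh^{-1}l^{-1}$ for $h$ near $1$. By analyticity the latter holds for all $h\in M$. Thus $g'g^{-1}$ fixes all of $\psi\circ Z$, and $g=g'$.
\end{proof}

\section{The Algebra of Symmetries}\label{s:alg}

From now on $\Xi$ is the process of Proposition \ref{prop:rigid}. Let $\fz$ be the Lie algebra of $Z$, let $d=\dim\fz$, and let $\fz_z$ be the Lie algebra of the stabilizer of $z$. No non-zero element lies in almost every $\fz_z$. The space $V$ is central in $\fz$, and $V\cap\fz_z=V_{x(z)}$ almost everywhere.

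We often use the following consequence of Fubini's theorem. If a property holds almost everywhere, then for almost every $z$ it holds at $gz$ for a dense set of $g$ in any given closed subgroup of $Z$.

\subsection{Seeds}

A \emph{flag} in $V$ is a line inside a plane. It gives order $2$ to the line, order $1$ to the rest of the plane, and order $0$ to other vectors. Adding orders defines a filtration of $V^{\otimes n}$. The \emph{order at $x$} refers to the flag $V_x^2\subset V_x$. Differentiating in $x$ lowers it by at most one.

Two flags are \emph{opposite} if neither line lies in the other plane. In that case $V$ has a basis with orders $(2,0)$, $(1,1)$, $(0,2)$, and the two orders of each monomial in $V^{\otimes n}$ add up to $2n$. Consequently,
\begin{equation}\label{eq:opp}
\parbox{0.8\textwidth}{if $r<n$, then the tensors of order $>r$ for one or the other of two opposite flags span $V^{\otimes n}$.}
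\end{equation}
Since $\gamma''>0$, the flags at distinct points of $I$ are opposite.

A \emph{seed} of type $(n,r)$, where $0\le r<n$, is a linear map $\iota:V^{\otimes n}\to\fz$ which, for almost every $z$, sends the tensors of order $>r$ at $x(z)$ into $\fz_z$. Its \emph{excess} is $n-r$. The inclusion of $V$ is a seed of type $(1,0)$.

\begin{lemma}\label{lem:seed}
A seed of type $(n,r)$ kills all tensors of order $>r+d$ at any $x$. A non-zero seed has excess at most $d$.
\end{lemma}

\begin{proof}
For $i\ge1$ let $M_i(x)$ be the image of the tensors of order $\ge r+i$ at $x$. Off a finite set, these form decreasing analytic bundles, and derivatives of sections of $M_{i+1}$ lie in $M_i$. If $M_i=M_{i+1}$, then $M_i$ is constant. It then lies in almost every $\fz_z$, so it is zero. Hence $M_{d+1}=0$. The second assertion follows from \eqref{eq:opp}.
\end{proof}

Let $e$ be the largest excess of a non-zero seed. Let $W$ be the span of the images of all seeds of excess $e$. For $i\in\Z$, let $W^i_x$ be the span of the images under these seeds of the tensors of order $\ge r+i$ at $x$. Thus $W^i_x=0$ for $i>d$, $W_x^i=W$ for very negative $i$, and $W^1_{x(z)}\subset\fz_z$ almost everywhere. The next lemma is the only place where transcendence is used.

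\begin{lemma}\label{lem:W}
\begin{enumerate}[label=(\alph*)]
\item $W$ is abelian.
\item $W^1_x+W^1_{x'}=W$ for $x\ne x'$.
\item A non-zero functional on $W$ vanishes on $W^2_x$ for only finitely many $x$.
\item Let $P(t)$ be a semi-algebraic one-parameter family of proper subspaces of $W$. Then only countably many $x$ satisfy $W^1_x\subset P(t)$ for some $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $x(gz)=x(z)$, for almost every $z$ a seed sends tensors of order $>r$ at $x(z)$ into the ideal $\bigcap_g\fz_{gz}$. So the bracket of seeds of types $(n,r)$ and $(n',r')$ is a seed of type $(n+n',r+r')$. If both have excess $e$, it vanishes. Part (b) is \eqref{eq:opp}.

The curve $x\mapsto V_x$ is transcendental by assumption. By biduality, so is its dual curve $x\mapsto V_x^2$.

(c) Suppose that the functional vanishes on infinitely many $W_x^2$. Let $\tau$ be its composition with a seed $\iota$ of excess $e$. By analyticity, $\tau$ kills the tensors of order $>n$ at every $x$. Given $x\ne x'$, it is therefore supported on monomials both of whose orders equal $n$. So $\tau$ is annihilated by the element of $\mathfrak{sl}(V)$ with eigenvalues $1,0,-1$ on $V_x^2$, $V_x\cap V_{x'}$, $V^2_{x'}$.

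These elements have no common invariant complex line or plane. Such a line would lie in all but one of the $V_x$, and such a plane would contain all but one of the $V_x^2$. Hence they generate $\mathfrak{sl}_3$ or $\mathfrak{so}_3$ over $\mathbb C$. In the second case the lines $V_x^2$ lie on a conic, which is excluded. So $\tau$ is $SL(V)$-invariant. But invariant tensors have order $n>r$ at every $x$, so $\iota$ kills them. Thus $\tau=0$.

(d) Choose finitely many seeds which span $W$. Let $k$ be a countable field over which they and the family are defined. For all but countably many $x$, both $V_x$ and $V_x^2$ have transcendence degree $2$ over $k$. Suppose that $W_x^1\subset P(t)$ for such an $x$, and choose one of the seeds whose image is not in $P(t)$. Consider the variety of complex flags whose tensors of order $>r$ are sent into $P(t)$. By \eqref{eq:opp} it contains no opposite pair.

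This variety is defined over a field of transcendence degree at most $1$ over $k$. So on a component through the flag at $x$, neither the line nor the plane is constant. But then two generic flags of this component are opposite. Otherwise every plane would contain all the lines, and the plane would be constant.
\end{proof}

\subsection{Derivations}

For a subspace $S\supset W$ of $\fz$, put $S_z=S\cap\fz_z$. Push a probability measure equivalent to $m$ forward under $z\mapsto S_z$. By exhaustion in order of dimension, the result is a countable sum of mutually singular measures of the following kind. Each is carried by a connected analytic submanifold $B$ of a Grassmannian, and gives no mass to analytic submanifolds of lower dimension. We call the $B$ \emph{charts}.

An analytic identity that holds with positive measure on a chart holds on all of it. We may remove proper analytic subsets and subdivide charts, so we assume that any given analytic maps have constant rank.

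For $P\in B$ we have $T_PB\subset\operatorname{Hom}(P,S/P)$. Let $S_z^2\subset S_z$ be the common kernel of the tangent vectors at $S_z$. A linear map $D:S\to\fz$ is a \emph{derivation} if, for almost every $z$, there is $\xi\in T_{S_z}B$ such that
\[
Dc\equiv\xi c\pmod{\fz_z}\qquad(c\in S_z).
\]
Call $S$ \emph{reachable} if it is obtained from $W$ by finitely many steps $S\mapsto S+DS$, where $D$ is a derivation and $S+DS$ is abelian. Call $z$ \emph{active} if $W\not\subset\fz_z$. The active points have positive measure.

If $P\not\supset W$, then by Lemma \ref{lem:W}(b) at most one $x$ satisfies the analytic condition $W^1_x\subset P$. After subdividing, $x(z)$ is therefore an analytic function of $S_z$ on each chart of active points.

\begin{lemma}\label{lem:chain}
Let $S$ be reachable. After removing a null set from $\Omega$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $z$ is not active, then $S_z=S$.
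\item If $x(z)\ne x(z')$, then $S_z+S_{z'}=S$.
\item A non-zero functional on $S$ vanishes on $S_z^2$ only for a null set of $z$.
\item Let $S'=S+DS$ be a further step and let $D'$ be a derivation of $S'$. Then $D'|_S$ is a derivation. If $D'|_S=0$, then $D'D$ is a derivation of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $S=W$, parts (a)--(c) follow from Lemma \ref{lem:W}, because $W^2_{x(z)}\subset S_z^2$. Parts (a) and (b) pass to $S'$ because $DS_z\subset S'_z+S$.

Each chart $B'$ of $S'$ may be assumed to map analytically to a chart $B$ of $S$ under $P'\mapsto P'\cap S$. The vector $\xi$ belonging to $D$ is determined by $P'$ and is analytic on $B'$. Write $\xi=\sum\xi_i\partial_i$ in local coordinates $t_i$ on $B$. For a function $c:B\to S$ put $\hat c=Dc-\sum\xi_i\partial_ic$. If $c(P)\in P$ for all $P$, then $\hat c(P')\in P'$ for all $P'$. For a tangent vector $\eta$ of $B'$,
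\begin{equation}\label{eq:hat}
\partial_\eta\hat c=\sum_k(\partial_\eta t_k)\,\widehat{\partial_kc}-\sum_i(\partial_\eta\xi_i)\,\partial_ic .
\end{equation}
If $c$ is a section of the bundle $S^2$, then each $\partial_kc$ takes values in $P$. So \eqref{eq:hat} lies in $P'$. This shows that $DS_z^2\subset S'^2_z+S$. Since also $S_z^2\subset S'^2_z$, part (c) passes to $S'$.

For (d), let $\eta$ be the tangent vector belonging to $D'$. Its image in $TB$ serves for $D'|_S$. If $D'|_S=0$, this image is zero. Then \eqref{eq:hat} gives $D'Dc=D'\hat c\equiv-\sum(\partial_\eta\xi_i)\partial_ic$ modulo $\fz_z$, for every section $c$ with $c(P)\in P$.
\end{proof}

The next proposition will rule out nonlinear divergence.

\begin{proposition}\label{prop:nobi}
Let $S$ be reachable. A bilinear map $q$ is zero in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $q:S\times S\to\fz$ is a derivation in each variable, and $q(S_z,S_z)\subset\fz_z$ almost everywhere.
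\item $q:S\times V\to\fz$ is a derivation in the first variable, and $q(S,V_{x(z)})\subset\fz_z$ almost everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $q\ne0$. In each variable which ranges over $S$, we descend the chain from $S$ to $W$. At each step we restrict $q$ if the restriction is non-zero, and otherwise we compose that variable with $D$. The map stays non-zero. The hypotheses persist, by Lemma \ref{lem:chain}(d) and the inclusion $DS_z\subset S_z'+S$. So we may assume that $S=W$.

Write $W'$ for the second space, which is $W$ or $V$. Write $W'^i_x$ for its filtration and $e'\in\{e,1\}$ for its excess. A derivation maps $W^2_x$ into $\fz_z$, where $x=x(z)$. So in both cases $q$ maps
\[
W^1_x\times W'^1_x,\qquad W^2_x\times W',\qquad W\times W'^2_x
\]
into $\fz_z$. Composing $q$ with seeds of types $(n,r)$ and $(n',r')$ therefore gives a seed of type $(n+n',r+r'+1)$. Its excess is $e+e'-1\ge e$. Hence $q$ takes values in $W$, and $q(W^i_x,W'^2_x)\subset W^{i+1}_x$ for all $i$ and $x$.

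It follows that $q(\cdot,b)$ is a nilpotent endomorphism of $W$ whenever $b$ lies in some $W'^2_x$. As it is a derivation, the vector field which it induces on the Grassmannian is tangent to every chart. Its orbits are algebraic curves. By Lemma \ref{lem:W}(d), the field annihilates the function $x$ on charts of active points. Such $b$ span $W'$, by Lemma \ref{lem:W}(c) if $W'=W$. So the last conclusion holds for all $b$.

The space $W^1_x$ is spanned by sections that depend only on $x$. Therefore $q(W^1_{x(z)},W')\subset\fz_z$ for active $z$, and this is clear for the other $z$. Similarly $q(W,W'^1_{x(z)})\subset\fz_z$, by symmetry in case (i) and by assumption in case (ii). So the seeds above have type $(n+n',r+r')$. Their excess is $e+e'>e$, and they vanish.
\end{proof}

Fix a reachable $S$ of maximal dimension. Let $\fl\subset\mathfrak{gl}(S)$ be the set of derivations with values in $S$. These are the endomorphisms whose vector fields are tangent to every chart, so $\fl$ is a Lie algebra. Let $L\subset GL(S)$ be the corresponding connected group, with a right-invariant Riemannian metric.

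If some $L$-orbit of proper subspaces of $S$ contains $S_z$ with positive measure, let $O$ be such an orbit. Otherwise let $O$ be the set of all proper subspaces.

\begin{lemma}\label{lem:null}
For every $L$-orbit in $O\times O$, the pairs $(z_1,z_2)$ with $(S_{z_1},S_{z_2})$ in that orbit form an $m\otimes m$-null set.
\end{lemma}

\begin{proof}
This is clear unless $O$ is an orbit. The commutator group $L'=[L,L]$ has an algebraic Lie algebra, so its orbits are semi-algebraic manifolds. If one of them meets a chart, it lies in the chart near the point of intersection. By Lemma \ref{lem:W}(d), $x$ is locally constant there. So $x$ takes only countably many values on an $L'$-orbit in $O$, and such orbits are null.

For $P_1,P_2\in O$, the stabilizer of $P_1$ in $L$ is conjugate to that of $P_2$. Hence it moves $P_2$ within $L'P_2$. The lemma follows from Fubini's theorem.
\end{proof}

\section{Applying the Shearing Argument}\label{s:shear}

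Let $U=V\oplus S$ be the external orthogonal sum, with open unit ball $\B$. For $v=(b,s)\in U$ write $T_v=\exp(b+s)$. Let $Z_U$ be the centralizer of these elements in $Z$. Put
\[
U_z=V_{x(z)}\oplus S_z,\qquad U_z^2=V^2_{x(z)}\oplus S_z^2 .
\]
Both spaces are constant on $Z_U$-orbits, and parts (b) and (c) of Lemma \ref{lem:chain} hold for $U$. We let $L$ act on $U$, trivially on $V$.

Choose increasing compact sets $C_k\subset\Omega$, with conull union, which have the following properties. On $C_k$, Lemma \ref{lem:chain} holds, and $S_z$ and its chart depend continuously on $z$. There is $r_k>0$ such that
\begin{equation}\label{eq:free}
T_cz\ne z\quad\text{for }z\in C_k,\quad c\in(V\ominus V_{x(z)})\cup(S\ominus S_z),\quad 0<|c|\le r_k .
\end{equation}
Let $C$ be one of these sets. We take it so large that $S_z\in O$ on a part of $C$ of positive measure, and that only $1\in Z$ fixes almost every point of $C$. The latter is possible by Proposition \ref{prop:rigid}(c), applied to the restriction of $m_1$ to $C\times C$.

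\subsection{Generic Configurations}

We use two scales, $R$ on $V$ and $K$ on $S$, and write $\Delta(b,s)=(Rb,Ks)$. Given $R_j$ and a finite set $F_j\subset V\cap\frac12\B$, an \emph{anchor} of a configuration $\Xi$ is a pair $(b,z)$ with $b\in F_j$ and $z\in C\cap T_{R_jb}\Xi$.

\begin{lemma}\label{lem:gen}
There are $R_j\to\infty$, finite sets $F_j$, and sets $X_j$ of configurations of positive probability such that the following hold for all $\Xi_j\in X_j$, all $K_j\ge1$, and all $A_j\to\Id$ in $L$. Write $\Xi_j(v)=T_{A_j\Delta_jv}\Xi_j$.
\begin{enumerate}[label=(G\arabic*)]
\item For $w\in C_c(U)$, and for $f$ in any countable family of integrable functions fixed in advance, $\int w(v)f(\Xi_j(v))\,dv\to\int w\cdot\E f(\Xi)$.
\item Every $(b,z)$ with $|b|\le1/3$ and $z\in\operatorname{supp}(m|_C)$ is a limit of anchors of $\Xi_j$. Two anchors with different $x$ have $S_z\in O$.
\item Let $(b_j,z_j)\to(b,z)$ be anchors. Let $a$ be uniform in $\frac14\B\cap A_j^{-1}U_{z_j}$, and put $\Theta_j=\Xi_j(b_j+a)\setminus\{z_j\}$. Then $(a,\Theta_j)$ is tight. In any limit, the conditional law $\nu$ of $\Theta$ given $a$ has intensity at most $m$, and $\cD\nu=p(z)$. For compact $Q\subset\Omega$, the probability that $\Theta_j$ meets $Q\setminus C_k$ tends to $0$ as $j\to\infty$ and then $k\to\infty$.
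\end{enumerate}
\end{lemma}

\begin{proof}
For (G1), it suffices to treat a countable dense family of products $w_1(b)w_2(s)$. The error in the $V$-average against $w_1$ at scale $R$ tends to $0$ in $L^1$, by the mean ergodic theorem. By the maximal ergodic inequality, its averages over all centered balls in $S$ are then small, outside a set of small probability.

The same argument applies to pairs $(\Xi,z)$ with $z\in C\cap\Xi$, using the measure-preserving actions of $V_{x(z)}$ and $S_z$. Call such a pair \emph{good} if its averages over all centered balls in $S_z$ show an error of at most $1/j$ in each of the first $j$ tests from a countable family. The tests compare weighted $V_{x(z)}$-averages at scale $R$ with $\nu_{\Xi,z}$, and include the events of meeting $Q\setminus C_k$. The pairs that are not good have measure tending to $0$ as $R\to\infty$. The laws $\nu_{T_s\Xi,z}$, $s\in S_z$, have intensity $m$ and are sent to $p(z)$ by $\cD$. Laws of intensity at most $m$ form a compact convex set, and $\cD$ is continuous and affine. So (G3) holds provided that all anchors are good.

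By ergodicity there is a finite set $F\subset V$ such that, with probability as close to $1$ as we wish, the points of $C\cap T_f\Xi$, $f\in F$, are $1/j$-dense in $\operatorname{supp}(m|_C)$ and include two points as in (G2). Let $F_j$ be the sum of $F/R_j$ and a $1/j$-net of $V\cap\frac13\B$. Its size is bounded independently of $R_j$. So for large $R_j$ all anchors are good with high probability.
\end{proof}

In (G1) we include a convergence-determining family of bounded continuous functions. We also include the sums over $\Xi$ of a dense family of functions in $C_c(\Omega)$, and the squares of these sums. We include them again after cutting off to $\Omega\setminus C_k$ or to rational intervals in $x$, and after convolving with $\chi_t$, $t\in\mathbb N$. Counts of pairs of points in compact sets are then uniformly integrable. Also, most points of a compact set lie in some $C_k$, so in passing to limits we may treat $z\mapsto S_z$ as continuous.

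Fix a metric $\mathrm d\le1$ on configurations. For two configurations whose anchors $(b,z)$ and $(b,z')$ are paired off, put
\[
\cE(K,A)=\frac1{|\B|}\int_\B\mathrm d(T_{A\Delta v}\Xi,T_{\Delta v}\Xi')\,dv,\qquad
\tau(K,A)=K\max_{\text{anchors}}\dist(A^{-1}S_z,S_{z'}).
\]
Partitioning $X_j$ into countably many small pieces, we find $Y_j\subset X_j$ of positive probability with the following properties. The anchors of all its members are indexed by one finite set, and the two anchors in (G2) have fixed indices. For $\Xi,\Xi'\in Y_j$, corresponding anchors have the same $b$ and the same chart, are within $1/j$ of each other, and satisfy $|x-x'|\le1/(jR_j)$. Finally, $\cE(jR_j,\Id)\le1/j$ and $\tau(jR_j,\Id)\le1$.

The rest of this section proves the following.

\begin{proposition}\label{prop:step}
There is $\varepsilon>0$ with the following property. For infinitely many $j$, let $\Xi_j,\Xi_j'\in Y_j$, $K_j\ge jR_j$ and $A_j\in L$ be given, with
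\[
R_j\dist(A_j,\Id)\to0,\qquad\cE(K_j,A_j)\le\varepsilon,\qquad\tau(K_j,A_j)\le1 .
\]
Then there is $D\in\fl$ with $\|D\|\le1$ such that $\cE$ and $\tau$ tend to $0$ at $(K_j,e^{D/K_j}A_j)$ along a subsequence.
\end{proposition}

\subsection{Passing to the Limit}

Put $\Xi_j(v)=T_{A_j\Delta_jv}\Xi_j$ and $\Xi'_j(v)=T_{\Delta_jv}\Xi_j'$. We pass to subsequences freely. By (G1), the distribution of $(v,\Xi_j(v),\Xi_j'(v))$ converges to $dv\,d\Lambda_v$, where almost every $\Lambda_v$ is a $U$-invariant self-joining of $\Xi$. An \emph{incidence} is a pair $(v,z)$ with $z\in\Xi_j(v)$. We measure incidences by integrating in $v$ and counting in $z$.

For points $z,z'$ with the same chart, let $P=A_j^{-1}U_z$ and $P'=U_{z'}$. Define their \emph{tilt} to be
\[
\delta=\Delta_j(1-\pr_{P'})\pr_P ,
\]
where $\pr$ denotes orthogonal projection. If $z\in\Xi_j(v)$, $z'\in\Xi_j'(v)$ and $a\in P$, then
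\begin{equation}\label{eq:move}
z\in\Xi_j(v+a),\qquad T_{\delta a}z'\in\Xi'_j(v+a).
\end{equation}
Call $z$ and $z'$ \emph{$M$-partners} if $\|\delta\|\le M$ and $U_z,U_{z'}\in\{U_y:y\in C_M\}$. This condition is constant on $U$-orbits, and it implies $|x(z)-x(z')|=O(M/R_j)$.

Integrate in $v$ and count $M$-partners in $\Xi_j(v)\times\Xi_j'(v)$. This gives a measure in the variables $(v,z,z',\delta)$. Let $\pi^M$ be its limit, and let $\pi=\sup_M\pi^M$. Write $\pi^M_v$ and $\pi_v$ for the resulting measures on $\Omega^2$ at $v$. They have two properties.
\begin{enumerate}[label=(P\arabic*)]
\item For $\pi$-almost every point, $\delta$ preserves $V$ and $S$, its restriction to $S_z$ is tangent to the chart, and $\delta U_z^2=0$. If $z$ is active, then $\delta V=0$.
\item Given $z$ and $\delta$, the measure $\pi$ is invariant under $(v,z')\mapsto(v+a,T_{\delta a}z')$ for $a\in U_z$.
\end{enumerate}
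The second is \eqref{eq:move}. For the first, $A_j^{-1}S_z$ and $S_{z'}$ lie in one chart, and rescaled secants converge to tangent vectors. For active $z$, the number $x$ is a smooth function on the chart, so
\[
|x(z)-x(z')|\ll\dist(A_j,\Id)+M/K_j=o(1/R_j).
\]

We also note that partners are essentially unique. Suppose that $z$ has two $M$-partners in a given compact set, at some point of a bounded part of $v+P$. By \eqref{eq:move}, both stay in a larger compact set along all of that part. Since $x$ is injective on $\Xi$, (G1) shows that such incidences and their pairs contribute $o(1)$.

The next proof is a velocity averaging argument in the sense of \cite{GLPS}.

\begin{lemma}\label{lem:avg}
For almost every $v$, almost every $V$-ergodic component $\Lambda$ of $\Lambda_v$ satisfies $\pi^\Lambda\ge\pi_v$. In particular $\pi_v\in\mathcal C$.
\end{lemma}

\begin{proof}
Fix $M$, a function $w\in C_c^\infty(U)$, and a function $0\le f\in C_c(\Omega^2)$ which is smooth along $U$ in its second variable. Let $f_j(v)$ be the sum of $f$ over the $M$-partners at $v$, omitting the negligible pairs just described. Let $f_j^t$ be its convolution with $\chi_{t/R_j}$ in the $V$ variable. We claim that
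\begin{equation}\label{eq:strong}
\lim_{t\to\infty}\limsup_{j\to\infty}\int\big|w(v)\big(f_j^t(v)-\pi_v^M(f)\big)\big|\,dv=0 .
\end{equation}

Cut $I$ into short intervals $I_i$, and split $f^t_j=\sum_if_{j,i}$ according to $x(z)$. Let $\Gamma_i$ be the union of the spaces $U_y^\perp$ with $y\in C_M$ and $x(y)\in\overline{I_i}$. By Lemma \ref{lem:chain}(b), each non-zero frequency lies in at most two of these closed cones. We enlarge them slightly while keeping this property.

Each pair contributes to $f_{j,i}$ a function with bounded derivatives along its space $P$. Decompose smoothly in frequency and integrate by parts along $P$. This shows that the part of $wf_{j,i}$ with frequencies of size at least $\kappa$ outside the enlarged cone has $L^1$ norm $O(1/\kappa)$, uniformly for large $j$.

By Plancherel's theorem, the sum of the remaining high-frequency parts has squared $L^2$ norm at most $2\sum_i\|wf_{j,i}\|_2^2$. Partners are unique, so $f_{j,i}$ is bounded by the average against $\chi_t$ of a sum of $f_11_{I_i}$ over single points, for some $f_1\in C_c(\Omega)$. By (G1) and Lemma \ref{lem:pair}, this squared norm is $O(\sum_im(f_11_{I_i})^2)$ as $j\to\infty$ and then $t\to\infty$. That is small if the intervals are short. Finally, the low-frequency part of $wf^t_j$ converges to that of $w\pi^M_v(f)$. This proves \eqref{eq:strong}.

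Partners have equal $x$ in the limit. So $f_j^t(v)$ is asymptotically at most the average against $\chi_t$ of the sum of $f$ over pairs with equal $x$. As $t\to\infty$, that average tends to $\pi^\Lambda(f)$ by the ergodic theorem.
\end{proof}

\begin{lemma}\label{lem:tilt}
For $g\in Z_U$ and a neighborhood $\cW$ of $m_g$ in $\mathcal C$, there is a neighborhood $\mathcal V$ of $\Lambda_g$, independent of the sequence, with the following property. At every Lebesgue point of $v\mapsto(\Lambda_v,\pi_v)$, if $\Lambda_v\in\mathcal V$ then $\pi_v\in\cW$.
\end{lemma}

\begin{proof}
We work in a small ball about the Lebesgue point, and measure incidences per unit volume. Fix $k$ and $\eta>0$. Let $Q$ be a compact neighborhood of $gC_k$, and choose $l\geq k$ with $m(Q\setminus C_l)<\eta$. Choose $r'$ so small that the expected number of pairs of points of $\Xi\cap Q$ within $2r'$ of each other is less than $\eta$. By \eqref{eq:free}, there are $r\le r_l$ and $r''\in(0,r'/2)$ such that
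\[
2r''<\dist(T_cz',z')<r'/2
\]
whenever $z'\in C_l$, the vector $c$ is as in \eqref{eq:free}, and $r/2\le|c|\le r$.

Call an incidence $(v,z)$ with $z\in C_k$ \emph{regular} if $\Xi_j'(v)$ has exactly one point $z'$ within $r'$ of $gz$, and this point is within $r''$ of $gz$. If $\mathcal V$ is small, the irregular incidences have measure $O(\eta)$. Outside a further set of measure $O(\eta)$, both $gz$ and $z'$ lie in $C_l$. If $r''$ is small, they then have the same chart.

Choose an orthonormal basis of $P$ adapted to $V\oplus S$, and let $a$ be one of its vectors. If $|\delta a|$ is large, then by \eqref{eq:move} the incidence $(v+ta,z)$ is irregular for $r/2\le t|\delta a|\le r$. So irregular incidences fill half of a short segment starting at $(v,z)$. By the one-dimensional maximal inequality, this happens on a set of measure $O(\eta)$. The remaining incidences have an $M$-partner near $gz$, for some fixed $M$. Taking $k$ large and $\eta,r'$ small gives $\pi_v\in\cW$.
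\end{proof}

Fix a small compact neighborhood $\cN_0$ of $1$, and let $\cW_0$ correspond to it under Proposition \ref{prop:rigid}(c). By the last two lemmas, for almost every $v$ with $\pi_v\in\cW_0$ there is $u(v)\in\cN_0$ such that
\begin{equation}\label{eq:u}
\Lambda_v=\Lambda_{u(v)},\qquad\pi_v=m_{u(v)} .
\end{equation}
Here $u(v)\in Z_U$, because $\Lambda_v$ is $U$-invariant.

\subsection{Regularity of the Displacement}

Let $\mathbb P$ be a probability measure equivalent to $m$, and put $n=\dim U$.

\begin{lemma}\label{lem:walk}
For each $\eta>0$ there is $c>0$ with the following property. Let $E_0,\dots,E_n$ be measurable subsets of a ball $\B'$, with $|E_0|>0$. Suppose that for $i<n$ and almost every $v\in E_i$,
\[
\mathbb P\{z:\text{almost all of }(v+U_z^2)\cap\B'\text{ lies in }E_{i+1}\}\ge\eta .
\]
Then $|E_n|\ge c|\B'|$.
\end{lemma}

\begin{proof}
We may take $\B'=\B$. Start at a uniform point of $E_0$ and take $n$ independent steps. For each step, draw $z$ from $\mathbb P$ and add a standard Gaussian vector in $U^2_z$. By Lemma \ref{lem:chain}(c) and compactness, there is $c'>0$ such that, from any point of $\B$, the step stays in $\B$ with probability at least $c'$, except for a set of $z$ of probability $\eta/2$. So the walk ends in $E_n$ with probability at least $(c'\eta/2)^n$.

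By Lemma \ref{lem:chain}(c) again, the $n$ subspaces almost surely span $U$. So the sum of the steps has a fixed absolutely continuous law, and $|E_n|$ is bounded below.
\end{proof}

\begin{lemma}\label{lem:analytic}
If $\varepsilon$ is small enough, then \eqref{eq:u} holds almost everywhere in $\B$, and $u(v)=u(0)\exp\ell(v)$ with $\ell:\B\to\fz$ real analytic.
\end{lemma}

\begin{proof}
Write $d\pi_v=dm(z)\,d\pi_{v,z}(z')$, where $\pi_{v,z}$ has mass at most one. By (P1) and (P2), $\pi_{v,z}$ is almost everywhere constant along $v+U_z^2$.

Let $\cW_i\subset\cW_0$ be a neighborhood of $m_1$. If $\pi_v\notin\cW_i$, then $\pi_{v,z}$ is at a definite distance from the unit mass at $z$, for a definite proportion of the $z$ in some compact set. This persists along $v+U_z^2$. By \eqref{eq:u} and Proposition \ref{prop:rigid}(c), it excludes $\pi_{v'}\in\cW_{i+1}$ at almost every $v'$ of that flat, if $\cW_{i+1}$ is small enough. So Lemma \ref{lem:walk} applies to $E_i=\{v\in\B:\pi_v\notin\cW_i\}$, with constants independent of the sequence. By Lemma \ref{lem:tilt}, $|E_n|\to0$ as $\varepsilon\to0$. Hence $|E_0|=0$ for small $\varepsilon$.

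We now know that
\begin{equation}\label{eq:flat}
u(v+a)z=u(v)z\qquad\text{for almost all }z,\ v\text{ and }a\in U_z^2 .
\end{equation}
For small $h$, put $u_h(v)=u(v)^{-1}u(v+h)$ on a smaller ball. Suppose that $u_h(v)$ lies outside a neighborhood $\cN_i'$ of $1$. By faithfulness and compactness, $\dist(u(v)z,u(v+h)z)$ is then bounded below for a definite proportion of the $z$ in some compact set. By \eqref{eq:flat}, $u_h$ avoids a smaller neighborhood $\cN'_{i+1}$ along the corresponding flats. Since $u_h\to1$ in measure as $h\to0$, Lemma \ref{lem:walk} shows that $u_h\to1$ in essential supremum. So we may take $u$ continuous. As $\cN_0$ is small, $u=u(0)\exp\ell$ with $\ell$ small and continuous, taking values in the Lie algebra of $Z_U$.

For almost every $z$, the relation \eqref{eq:flat} now holds for all $v$ and $a$, and at every point of $Z_Uz$. The elements fixing this orbit pointwise form a closed normal subgroup of $Z_U$. Modulo that subgroup, $\exp\ell$ is constant along $U_z^2$. Hence $\ell$ is constant along $U_z^2$ modulo its Lie algebra. In the sense of distributions,
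\[
\partial_a\ell\equiv0\pmod{\fz_z}\qquad(a\in U_z^2).
\]
Given $0\ne\xi\in U^*$ and $0\neq c\in\fz$, some such $z$ has $c\notin\fz_z$ and $\xi|_{U_z^2}\ne0$, by Lemma \ref{lem:chain}(c). By compactness, finitely many of these equations form an elliptic system with constant coefficients. So $\ell$ is analytic.
\end{proof}

\begin{lemma}\label{lem:linear}
There is $D\in\fl$ with $\|D\|\le1$ such that $u(b,s)=u(b,0)T_{Ds}$.
\end{lemma}

\begin{proof}
Let $\vartheta=u^{-1}du$. By (P2), for $\pi$-almost every $(v,z,\delta)$ with $v\in\B$,
\begin{equation}\label{eq:transport}
u(v+a)z=T_{\delta a}u(v)z\qquad(a\in U_z,\ v+a\in\B).
\end{equation}
Differentiating gives $\vartheta_{v+a'}(a)\equiv\delta a\pmod{\fz_z}$ for $a,a'\in U_z$. By (P1) and continuity, we obtain three facts, valid for all $v\in\B$ and almost every $z$:
\begin{itemize}
\item $\vartheta_v|_S$ is a derivation;
\item $\partial_{a'}\vartheta(a)\in\fz_z$ for $a,a'\in U_z$;
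\item if $z$ is active, then $\vartheta_v(V_{x(z)})$ lies in $\bigcap_{g\in Z_U}\fz_{gz}$.
\end{itemize}
Fix $v$. For $a\in S$ and $b\in U$, the Maurer--Cartan equation gives
\[
q(a,b):=\partial_b\vartheta(a)=\partial_a\vartheta(b)+[\vartheta(a),\vartheta(b)].
\]
The first expression shows that $q$ is a derivation in $a$. Derivations are stable under $\operatorname{Ad}Z_U$, since $S_{gz}=S_z$ for $g\in Z_U$. So the second expression shows that $q$ is a derivation in $b\in S$. By Proposition \ref{prop:nobi}(i), $q=0$ on $S\times S$.

Next, $q(S,V_{x(z)})\subset\fz_z$. For active $z$ this follows from the third fact. For other $z$ it follows from the second, because $S_z=S$. By Proposition \ref{prop:nobi}(ii), $q=0$ on $S\times V$.

So $\vartheta|_S$ is a constant derivation $D$. Its image commutes with $S$, and is abelian by the Maurer--Cartan equation. Since $S$ is maximal, $DS\subset S$. Finally $\|D\|\le1$, because $\cN_0$ is small.
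\end{proof}

\subsection{Using the Anchors}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Replace $A_j$ by $e^{D/K_j}A_j$ and form the limits again. This changes $A_j\Delta_jv$ by $Ds+o(1)$. So \eqref{eq:u} and \eqref{eq:transport} now hold on $\B$ with an analytic $u$ that depends only on $b$. Also $\tau$ stays bounded. We must show that $u=1$ and $\tau\to0$.

Let $(b_j,z_j)$ and $(b_j,z_j')$ be any sequence of corresponding anchors. Suppose that both converge to $(b,z)$, and that their tilts $\delta_j$ converge to $\delta$. We claim that
\begin{equation}\label{eq:anchor}
u(b+a)z=T_{\delta a}z\qquad(a\in U_z,\ |a|<1/4).
\end{equation}

Fix $\eta>0$ and a compact set $Q\subset\Omega$. For an incidence $(v,y)$ with $y\in Q$, put $P_y=A_j^{-1}U_y$. Call the incidence \emph{lost} unless, at every $v'\in(v+P_y)\cap\frac34\B$, the point $y$ has exactly one $M$-partner within $\eta$ of $u(v')y$. By \eqref{eq:u}, \eqref{eq:transport} and the uniqueness of partners, the lost incidences with $v\in\frac78\B$ have measure tending to $0$ as $j\to\infty$ and then $M\to\infty$.

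We need the same estimate when $v$ is restricted to $b_j+(P_{z_j}\cap\frac14\B)$. By (G3) and the nullity of the fibers of $x$, it is enough to consider those $y$ for which $U_y\in\{U_{y'}:y'\in C_k\}$ and $|x(y)-x(z)|\ge1/k$, with $k$ fixed. For these, $P_y+P_{z_j}=U$ with uniform transversality, by Lemma \ref{lem:chain}(b). Being lost is invariant along $P_y$. So the measure of lost incidences along the anchor's flat is at most a constant, depending on $k$, times their measure in $\frac78\B$. The same argument applies with the two configurations exchanged.

For $a\in P_{z_j}$, let $a'$ be its projection to $U_{z_j'}$. Then $\Xi_j'(b_j+a)=T_{\delta_ja}\Xi_j'(b_j+a')$. Let $\Theta$ and $\Theta'$ be joint limits of $\Xi_j(b_j+a)\setminus\{z_j\}$ and $\Xi_j'(b_j+a')\setminus\{z_j'\}$. We have shown that
\[
u(b+a)\Theta=T_{\delta a}\Theta'\quad\text{almost surely.}
\]
Take conditional laws given $a$ and apply $\cD$. By (G3) and equivariance, this gives \eqref{eq:anchor} for almost every $a$, and hence for all $a$.

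Putting $a=0$ and using (G2), we see that $u(b)$ fixes $\operatorname{supp}(m|_C)$ whenever $|b|\le1/3$. So $u=1$ there, and by analyticity $u=1$ on $\B$. Thus $\cE\to0$. Now \eqref{eq:anchor} reads $T_{\delta a}z=z$, so $\delta=0$ by \eqref{eq:free}. The anchors were arbitrary, so $\tau\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{s:end}

Suppose that the theorem fails, so that the last three sections apply. Choose $c\in(0,1)$ so small that replacing $K$ by $(1+c)K$ increases $\cE$ by at most $\varepsilon/2$.

Let $j$ be large and $\Xi,\Xi'\in Y_j$. Start with $K=jR_j$ and $A=\Id$, and repeat the following two operations. First replace $A$ by $e^{D/K}A$, with $D\in\fl$ and $\|D\|\le1$, so that $\cE\le\varepsilon/2$ and $\tau\le1/2$. Then replace $K$ by $(1+c)K$. Afterwards $\cE\le\varepsilon$ and $\tau\le1$ again.

Summing a geometric series shows that $\dist(A,\Id)\ll1/(jR_j)$ throughout. If the first operation were ever impossible, for infinitely many $j$, we would contradict Proposition \ref{prop:step}. So for some $j$ the procedure continues forever, for every pair in $Y_j$. Then $A$ converges in $L$, and since $\tau\le1$ its limit satisfies $AS_{z'}=S_z$ at every anchor.

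Apply this to the two anchors in (G2). As $\Xi$ ranges over $Y_j$, the pair $(S_{z_1},S_{z_2})$ stays in a single $L$-orbit in $O\times O$. But $z_1$ and $z_2$ are fixed translates of two distinct points of $\Xi$. By Proposition \ref{prop:rigid}(a), their joint law is absolutely continuous with respect to $m\otimes m$. Since $Y_j$ has positive probability, this contradicts Lemma \ref{lem:null}. \qed

\section{Proof of Theorems \ref{thm:mon}, \ref{thm:det} and \ref{thm:BT}}\label{s:appl}

In each case we view the rescaled sequence from a random origin. This gives a point process $\Pi_N$ on $\R$ with intensity tending to $dy$. We first explain why it suffices to prove that $\Pi_N$ tends to the unit Poisson process $\Pi$ when the parameters, if there are any, are also chosen at random.

Let $f$ be bounded and almost surely continuous at $\Pi$. Let $f_T$ be its average over translations by $[0,T]$. For fixed parameters, bounded translations change the law of $\Pi_N$ by $o(1)$ in total variation. Hence
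\[
\limsup_N\E\big|\E[f(\Pi_N)\mid\alpha,\theta]-\E f(\Pi)\big|\le\E|f_T(\Pi)-\E f(\Pi)| .
\]
The right side tends to $0$ as $T\to\infty$, since $\Pi$ is ergodic. So the conditional law of $\Pi_N$ tends to that of $\Pi$ in measure.

Now let $f$ indicate that $[0,s]$ is empty. Its conditional mean is $N^{-1}\sum_i(g_i-s)_++o(1)$, where the $g_i$ are the rescaled gaps. These convex functions of $s$ tend to $e^{-s}$, so their derivatives converge. This gives $P_N(s)\to1-e^{-s}$, and the convergence is uniform in $s$ by monotonicity.

Below we attach a coordinate $x$ to each point. We apply Theorem \ref{thm:rigid} to limits on compact intervals $I$ which carry all but an arbitrarily small part of the intensity. The second moment bounds give tightness and convergence of the intensities, and they pass to the limit by Fatou's lemma.

\begin{proof}[Proof of Theorem \ref{thm:mon}]
Let $(\alpha,\theta,s)$ be uniform in $\mathcal R\times[0,1]$. Consider the points
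\[
(x,y)=\big((n/N)^\theta,\ N(\alpha n^\theta+s+k)\big),\qquad n\le N,\ k\in\Z .
\]
Take a joint limit of $\theta$ and this process, and condition on $\theta$. Averaging over $s$ shows that the intensity is $d(x^{1/\theta})\,dy$.

For fixed $\theta$ and $n\ne n'$, the variable $\alpha(n^\theta-n'^\theta)\bmod1$ has density at most $1+O(|n^\theta-n'^\theta|^{-1})$. The error has mean $O(N^{-\theta}\log N)$ over $n,n'\asymp N$. This gives the second moment bound.

Put $\Lambda=\alpha N^{1+\theta}$, so that $y=\Lambda x+N(s+k)$. Replacing $s$ by $s+c/N$ adds $c$ to $y$. Replacing $\Lambda$ by $\Lambda+c$ adds $cx$. Replacing $\theta$ by $\theta(1+c/\Lambda)$, with $\Lambda$ fixed, adds $cx\log x+o(1)$ and changes $x$ by $o(1)$. In the coordinates $(\alpha,\theta,s)$, all three substitutions tend to the identity in $C^1$. So they change the law by $o(1)$ in total variation. Hence Theorem \ref{thm:rigid} applies with $\gamma(x)=x\log x$.
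\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
We use the lattice description of $\sqrt n$ due to Elkies and McMullen \cite{EM}. Put $A=N^{1-\sigma}$ and
\[
\Phi_A(X,Y)=\Big(\frac1X,\ \frac Y{2X}-AX^{-2\sigma}\Big).
\]
Let $(X,Y)\in\mathcal L_{N,s}$ correspond to $(k,n)$, with $X$ in a compact subset of $(0,1)$. Then $N(k+s-\sqrt n-n^{-\sigma})$ and the second coordinate of $\Phi_A(X,Y)$ differ by $o(1)$ whenever either is bounded. In that case $n/N=X^2+o(1)$. So it suffices to study $\Phi_A\mathcal L_{N,s}$.

First let $\mathcal L$ be a Haar-random affine lattice. Its intensity and its second factorial moment measure are Lebesgue measure; see \cite{EMV}. Thus $\Phi_A\mathcal L$ has Poissonian first and second moments, with intensity $2X\,dX\,dy$. The maps $Y\mapsto Y+2bX+2c$ give the shears $b+cx$. The map $(X,Y)\mapsto(e^{c/A}X,e^{-c/A}Y)$ gives the shear $(2\sigma-2)cx^{2\sigma}+o(1)$. As $\sigma$ is irrational, Theorem \ref{thm:rigid} applies with $\gamma(x)=x^{2\sigma}$. So $\Phi_A\mathcal L$ has a Poisson limit.

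To compare the two lattices, let $0\le h\le1$ be continuous with compact support, and put $f_h(\mathcal L)=\prod(1-h\circ\Phi_A)$, the product being over $\mathcal L$. The relevant points have size $O(A)$. So an affine map within $\eta A^{-2}$ of the identity moves their images by $O(\eta)$. Convolving on the group at this scale, we enclose $f_h$ between two functions of $C^8_b$ norm $O_\eta(A^{16})$ whose Haar integrals differ by $o(1)$ as $\eta\to0$, uniformly in $A$. Since $\sigma>63/64$, we have $A^{16}N^{-1/4}\log^2N\to0$. By Lemma \ref{lem:BV}, $\Phi_A\mathcal L_{N,s}$ has the same limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BT}]
We have $\mathcal A(E)=c(\theta)\alpha^{-1/\phi}E^\kappa$, where $\kappa=1/\theta+1/\phi$. Let $(\alpha,\theta,t)$ be uniform in $\mathcal R\times[1,2]$. To the level $E=m^\theta+\alpha n^\phi$ attach the point
\[
(x,y)=(m^\theta/E,\ \mathcal A(E)-Nt).
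\]
We restrict $x$ to a compact subinterval of $(0,1)$ and again condition the limit on $\theta$.

At points with bounded $y$, the derivatives of $y/N$ in $t$, $\alpha$ and $\theta$ are, up to $O(N^{-1}\log N)$,
\[
-1,\qquad\frac t\alpha\Big(\kappa(1-x)-\frac1\phi\Big),\qquad\frac{t\kappa}\theta\,x\log x+c_0+c_1x .
\]
Here $c_0$ and $c_1$ are smooth in the parameters and are $O(\log N)$, as are their derivatives. So each shear in $\operatorname{span}(1,x,x\log x)$ is produced, up to $o(1)$, by a substitution within $O(N^{-1}\log N)$ of the identity in $C^1$.

For the moments, fix $\theta$. Define $N_1$ and $N_2$ by $N_1N_2=N$ and $N_1^\theta=N_2^\phi$, and put $(p,q)=(m/N_1,n/N_2)$. The map $(p,q)\mapsto(x,\mathcal A(p^\theta+\alpha q^\phi))$ sends area to $\rho\otimes dy$, where $\rho$ is the Beta$(1/\theta,1/\phi)$ law. This gives the intensity.

Consider two lattice points with $|q-q'|\ge\eta$. The equations $y=y'=0$ have at most one solution $(\alpha,t)$, and it is non-degenerate. So the pair contributes, asymptotically, $N^{-2}$ times a Riemann integrable function of $(p,q,p',q')$. The sum over such pairs is therefore asymptotic to the corresponding integral, which is at most the product of the intensities.

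It remains to treat pairs with $|n-n'|=k\le\eta N_2$. For large $N$, two distinct points can contribute only if $k\ge1$ and $|m-m'|\asymp kN_1/N_2$. There are $O(NkN_1/N_2)$ such pairs, and each contributes $O(N^{-2}N_2/k)$. The total over $k$ is $O(\eta)$. Hence Theorem \ref{thm:rigid} applies with $\gamma(x)=x\log x$.
\end{proof}

\end{document}
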